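\documentclass[12pt]{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Nat}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\la}{\lambda}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\eb}{\boldsymbol{e}}
\newcommand{\hb}{\boldsymbol{h}}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\symp}{sp}
\DeclareMathOperator{\RS}{RS}
\DeclareMathOperator{\CT}{CT}

\begin{document}

\title[Andrews--Gordon identities for all highest weights]
{Dedekind's $\eta$-function and Andrews--Gordon identities for all highest weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Warnaar--Zudilin generalisation of the Rogers--Ramanujan
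identities to all ranks, levels and highest weights. The sum sides are
manifestly positive and are indexed by symplectic tableaux. We also prove
even-modulus analogues, the remaining conjectures of Warnaar and Zudilin, and
a conjecture of Bartlett and Warnaar.
\end{abstract}

\maketitle

\section{Introduction}

The Rogers--Ramanujan identities are the case $k=2$ of the identities of
Andrews and Gordon \cite{Andrews,Gordon},
\begin{equation}\label{AG}
\sum_{m_1,\dots,m_{k-1}}
\frac{q^{M_1^2+\cdots+M_{k-1}^2+M_p+\cdots+M_{k-1}}}{(q)_{m_1}\cdots(q)_{m_{k-1}}}
=\frac{(q^p,q^{2k-p+1},q^{2k+1};q^{2k+1})_\infty}{(q)_\infty}.
\end{equation}
Here $1\leq p\leq k$, $M_i=m_i+\cdots+m_{k-1}$,
$(a)_m=(a;q)_m=\prod_{i=0}^{m-1}(1-aq^i)$, and several arguments denote a
product. Warnaar and Zudilin \cite{WZ} proposed higher-rank versions of
\eqref{AG} which also contain Macdonald's identities \cite{Mac72} for powers of
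the Dedekind $\eta$-function.

To describe these, fix integers $k,N\geq2$, put $n=\lfloor N/2\rfloor$, and let
$C$ be the Cartan matrix of $\mathrm A_{N-1}$. For
$m_i^{(a)}\in\Nat=\{0,1,\dots\}$, where $1\leq a\leq N-1$ and $1\leq i\leq k-1$,
let $M_i^{(a)}=m_i^{(a)}+\cdots+m_{k-1}^{(a)}$. If $f$ is a function of these
integers, we write
\begin{equation}\label{S}
S_0[f]=\sum f\cdot
\frac{q^{\frac12\sum_{a,b=1}^{N-1}\sum_{i=1}^{k-1}C_{ab}M_i^{(a)}M_i^{(b)}}}
{\prod_{a=1}^{N-1}\prod_{i=1}^{k-1}(q)_{m_i^{(a)}}},
\end{equation}
summed over all $m_i^{(a)}\in\Nat$. For the other side of the identities let
$\kappa=2k+N-1$, $\varepsilon=(-1)^{N-1}$, $\rho_i=(N+1)/2-i$ for $1\leq i\leq n$, and
\[
d(v)=\prod_{i=1}^n v_i^{N-2n}\prod_{1\leq i<j\leq n}(v_i^2-v_j^2).
\]
With $\abs{v}=\sum v_i$ and $\|v\|^2=\sum v_i^2$, we attach to each partition
$\mu\subseteq((k-1)^n)$ the series
\begin{equation}\label{R}
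R_0(\mu)=\frac1{(q)_\infty^{N(N-1)/2}}\sum_{v\in\mu+\rho+\kappa\Z^n}
\varepsilon^{(\abs v-\abs{\mu+\rho})/\kappa}\,\frac{d(v)}{d(\rho)}\,
q^{\frac{\|v\|^2-\|\mu+\rho\|^2}{2\kappa}}.
\end{equation}
For odd $N$ these are the specialised characters of all standard
$\mathrm C_n^{(1)}$-modules of level $k-1$. For even $N$ they are specialised
characters of type $\mathrm A_{2n}^{(2)}$. If $k=1$ is allowed, then $R_0(0)=1$
is Macdonald's $\eta$-function identity.

Conjectures 1.1 and 2.2 and Theorem 2.1 of \cite{WZ} assert that
\begin{equation}\label{WZ}
S_0\Big[q^{\sum_{a=1}^{N-1}\sum_{i=p}^{k-1}(-1)^{a-1}M_i^{(a)}}\Big]
=R_0\big(((k-p)^n)\big)\qquad\text{for $p\in\{1,k\}$}.
\end{equation}
(The sign is printed there as $(-1)^a$; for even $N$, \eqref{AG} and
\cite[Theorem 1.2]{WZ} require $(-1)^{a-1}$.) The main theorem of \cite{WZ} is
the case $k=2$. The vacuum case $p=k$ is due to Feigin and Stoyanovsky
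\cite{FS,Stoyanovsky} for odd $N$, and to Creutzig and Garner \cite{CG} for even
$N$. For $k=2$, further sums with linear terms have recently been evaluated by
Milas \cite{Milas}. We know of no earlier proof of the case $p=1$ for general $k$
and $N$.

For $N\geq3$ and $1<p<k$, equation \eqref{WZ} is false: the left side has
constant term $1$ and the right side has a larger one. Our main result supplies
a sum side for these $p$, and in fact for every $\mu$.

For $I\subseteq[N]=\{1,\dots,N\}$ let
\begin{align*}
I^+&=\{a\in[N-1]:a\notin I,\ a+1\in I\},\\
I^-&=\{a\in[N-1]:a\in I,\ a+1\notin I\}.
\end{align*}
To a sequence $T=(T_1,\dots,T_{k-1})$ of subsets of $[N]$ we attach the linear form
\begin{equation}\label{L}
L_T=\sum_{c=1}^{k-1}\bigg(\sum_{a\in T_c^+}M_{k-c}^{(a)}
-\sum_{a\in T_c^-}M_{k-c+1}^{(a)}\bigg),
\end{equation}
where $M_k^{(a)}=0$. A tableau is identified with the sequence of its columns,
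padded with empty sets.

\begin{theorem}[Generalised Andrews--Gordon identities]\label{thmAG}
For $k,N\geq2$ and every partition $\mu\subseteq((k-1)^n)$,
\[
\sum_T S_0\big[q^{L_T}\big]=R_0(\mu).
\]
The sum is over the semistandard tableaux $T$ of shape $\mu$ with entries in
$[N]$ such that, for each $i$, the $i$th entry of the first column is at least $2i$.
\end{theorem}

Subtracting $1$ from all entries gives the symplectic tableaux of King
\cite{King} for odd $N$, and the odd symplectic tableaux of Proctor
\cite{Proctor88} for even $N$. We note three special cases.
\begin{enumerate}
\item For $N=2$ and $\mu=(k-p)$ there is one tableau, and
$L_T=M_p+\cdots+M_{k-1}$. By the triple product identity this is \eqref{AG} for
every $p$.
\item For $\mu=0$ we obtain the theorems of \cite{FS,Stoyanovsky,CG}.
\item For $\mu=((k-p)^n)$ we obtain the right side of \eqref{WZ} for every $p$.
For example, when $N=4$, $k=3$ and $p=2$,
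\[
S_0\Big[q^{M_2^{(1)}+M_2^{(3)}}+q^{M_2^{(2)}}\Big]=R_0((1,1))
=2+12q+34q^2+101q^3+\cdots.
\]
\end{enumerate}
For the largest rectangle the sum over tableaux can be replaced by a single term.

\begin{theorem}\label{thmp1}
Equation \eqref{WZ} holds for $p=1$ and all $k,N\geq2$.
\end{theorem}

Our proofs do not use the known cases. We write \eqref{S} as a constant term in
$k-1$ variables, following the method of Cherednik and Feigin \cite{CF}, and
evaluate it by a form of level--rank duality. The tableaux then come from the
reflection principle of Gessel and Zeilberger \cite{GZ}, applied to difference
operators of $q$-Toda type. The link between such operators and sums like
\eqref{S} goes back to \cite{FFJMM}.

\section{Further identities}

Theorem~\ref{thmAG} has an even-modulus companion. Define $S_1$ by replacing
each $(q)_{m_{k-1}^{(a)}}$ in \eqref{S} by $(q^2;q^2)_{m_{k-1}^{(a)}}$. Define
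$R_1$ by \eqref{R} with $\kappa=2k+N-2$ and $\rho_i=N/2-i$. In $S_1$, the form
\eqref{L} is to be read with $M_k^{(a)}=-M_{k-1}^{(a)}$.

\begin{theorem}[Generalised Bressoud identities]\label{thmB}
For $k,N\geq2$ and every partition $\mu\subseteq((k-1)^n)$,
\[
\sum_T S_1\big[q^{L_T}\big]=e_\mu R_1(\mu),
\]
where $e_\mu=2$ if $N$ is even and $\mu_n>0$, and $e_\mu=1$ otherwise. The sum
is over the semistandard tableaux $T$ of shape $\mu$ with entries in $[N]$ whose
first two columns together contain at most $b$ entries $\leq b$, for each $b$.
\end{theorem}

These are Proctor's orthogonal tableaux \cite{Proctor90}. The case $N=2$ gives
Bressoud's identities \cite{Bressoud} for all $p$, and the case $\mu=0$ is
Conjecture 2.4 of \cite{WZ}. Thus all the conjectures of \cite{WZ} are true.

Bartlett and Warnaar \cite[Conjecture 3.6]{BW} conjectured a three-parameter
refinement in terms of Hall--Littlewood polynomials, and proved it for $k=2$ and
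for $N=2$. Let $P'_\la(x;q)$ be the Hall--Littlewood function $P_\la$ with
parameter $q$ on the alphabet $\{x_aq^s\}_{s\geq0}$, and let $m_i(\la)$ be the
multiplicity of $i$ in $\la$. Put
$\RS_m(\beta,\gamma)=\sum_{j=0}^m\qbin mj\beta^j\gamma^{m-j}$ and
\[
h_\la(\beta,\gamma)=\prod_{i=1}^{k-1}\RS_{m_{2i-1}(\la)}(\beta,\gamma)
\prod_{i=1}^{k-2}\RS_{m_{2i}(\la)}(\beta\gamma,1).
\]
Up to notation and normalisation, their conjecture is the following statement.

\begin{theorem}\label{thmBW}
Let $k,N\geq2$, $u_a=u^{(-1)^{a-1}}$ and $\abs{M^{(a)}}=\sum_iM_i^{(a)}$. Then
\begin{multline*}
\sum_{\la_1\leq2k-2}h_\la(\beta,\gamma)\,q^{\abs\la/2}P'_\la(u_1,\dots,u_{N-1};q)\\
=S_0\bigg[\big({-\gamma}q^{1/2-M_1^{(1)}}/u\big)_{M_1^{(1)}}
\prod_{a=1}^{N-1}u_a^{2\abs{M^{(a)}}}
\big({-\beta}u_aq^{1/2+M_{k-1}^{(a)}}\big)_\infty\bigg].
\end{multline*}
\end{theorem}

\section{Constant term identities}

From now on $0<q<1$, which loses no generality, and $\ell=k-1$. A function of
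$y=(y_1,\dots,y_\ell)$ is \emph{invariant} if it is unchanged by permutations and
inversions of the $y_j$. A $\pm$ in an exponent inside a product means that both
signs are taken, and $[y^\nu]$ denotes coefficient extraction. For
$\alpha,\beta\in(-1,1)$ let $\theta_\alpha=\prod_j(\alpha y_j^{\pm})_\infty$,
\[
\ip f=\frac{(q)_\infty^\ell}{2^\ell\ell!}\,\CT\bigg(\frac{f}{\theta_\beta}
\prod_j(y_j^{\pm2})_\infty\prod_{i<j}(y_i^\pm y_j^\pm)_\infty\bigg),
\qquad \ip f_\alpha=\ip{f/\theta_\alpha},
\]
where $\CT$ is the average over the torus $\abs{y_j}=1$.

Let $w$ run over the $2\ell$ variables $y_j^{\pm1}$. For $w=y_j^{\pm1}$ let
$\Gamma_w$ be the substitution $w\mapsto qw$, and put
\[
A_w=\frac{(1-\alpha w)(1-\beta w)}{(1-w^2)(1-qw^2)}
\prod_{i\neq j}\frac1{(1-wy_i)(1-w/y_i)}.
\]
For a Laurent polynomial $\phi$ define
\[
\mathcal A[\phi]=\sum_w\phi(w)A_w\Gamma_w,\qquad B=1-\sum_wA_w,\qquad
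D=\mathcal A[1]+B.
\]
We need the Koornwinder polynomials with $t=0$ and boundary parameters
$(\alpha,\beta,0,0)$. The following properties are the corresponding special
case of the results of van Diejen and Emsiz \cite{vDE}; see also
\cite{Koornwinder,Gustafson}.

\begin{theorem}[\cite{vDE}]\label{thmK}
The invariant Laurent polynomials have a basis $K_\la$, indexed by partitions
with at most $\ell$ parts, in which $K_\la$ is the orbit sum of $y^\la$ plus a
real combination of orbit sums lower in dominance order. With $\la_0=\infty$,
$\la_{\ell+1}=0$ and $p_1=\sum_j(y_j+y_j^{-1})$,
\begin{gather}
\ip{K_\la K_\nu}_\alpha=\delta_{\la\nu}\mathcal N_\la,\qquad
\mathcal N_\la=\frac{\prod_{i=1}^\ell(q)_{\la_i-\la_{i+1}}}{(\alpha\beta q^{\la_\ell})_\infty},
\qquad DK_\la=q^{-\la_1}K_\la,\label{orth}\\
\begin{split}
p_1K_\la={}&(\alpha+\beta)q^{\la_\ell}K_\la
+\sum_{i=1}^\ell(1-q^{\la_{i-1}-\la_i})K_{\la+\eb_i}\\
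&+\sum_{i=1}^\ell(1-q^{\la_i-\la_{i+1}})
(1-\delta_{i\ell}\alpha\beta q^{\la_\ell-1})K_{\la-\eb_i}.
\end{split}\label{Pieri}
\end{gather}
\end{theorem}

In particular $\ip1=1$. The product of $A_w$ and the weight of $\ip{\cdot}_\alpha$
depends on $w=y_j^{\pm1}$ through
\[
\frac{(q^2w^2,w^{-2})_\infty}{(\alpha qw,\alpha/w,\beta qw,\beta/w)_\infty}
\prod_{i\neq j}(qwy_i^\pm,y_i^\pm/w)_\infty.
\]
This is holomorphic for $1\leq\abs w\leq1/q$ and is unchanged by $w\mapsto1/(qw)$,
a substitution which interchanges $f$ and $\Gamma_wf$ for invariant $f$. Hence,
for invariant $f,g$ holomorphic on $(\mathbb C^\times)^\ell$,
\begin{equation}\label{adj}
\ip{g\,\mathcal A[\phi]f}_\alpha=\ip{f\,\mathcal A[\phi^*]g}_\alpha,
\qquad\phi^*(w)=\phi(1/(qw)).
\end{equation}

The next result is an analogue, with two free parameters, of the Gaussian
integrals in \cite{CF}. A tilde indicates that $\alpha$ is replaced by
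$\tilde\alpha=q/\alpha$.

\begin{proposition}\label{propG}
Let $q^{1/2}<u<q^{-1/2}$ and $\alpha=-q^{1/2}u$. Then
\[
\ip{K_\la\tilde K_\nu}=G(\la,\nu):=q^{\frac12\|\la-\nu\|^2}u^{\abs\la-\abs\nu}.
\]
\end{proposition}

\begin{proof}
Since $\Gamma_w\theta_{\tilde\alpha}/\theta_{\tilde\alpha}
=-(1-\alpha w)/(\alpha w(1-\tilde\alpha w))$, we have
\[
U:=\theta_{\tilde\alpha}^{-1}\tilde D\,\theta_{\tilde\alpha}
=-\alpha^{-1}\mathcal A[w^{-1}]+\tilde B.
\]
By \eqref{adj} its adjoint for $\ip\cdot_\alpha$ is
$U^*=-q\alpha^{-1}\mathcal A[w]+\tilde B$, and a direct calculation gives
\begin{equation}\label{comm}
Dp_1-p_1D=\alpha(1-q^{-1})(U-U^*).
\end{equation}
Let $f$ be an invariant Laurent polynomial. The possible simple poles of $Uf$ at
$y_j=\pm1$ and $y_i=y_j^{\pm1}$ are absent by invariance. Those at $qw^2=1$
cancel, because there $\Gamma_wf=f$ and $-(1-\alpha w)/(\alpha w)=1-\tilde\alpha w$.
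So $U$, and hence $U^*$, preserves the invariant Laurent polynomials.

Under $y\mapsto sy$ with $s\to\infty$ we have $wA_w=O(1/s)$. Also
$\tilde B=O(1/s)$, because $\sum_j\prod_{i\neq j}(1-y_i/y_j)^{-1}=1$. Thus
$U^*K_\la$ involves only $K_\nu$ with $\abs\nu<\abs\la$. By adjointness $UK_\la$
involves only $K_\nu$ with $\abs\nu>\abs\la$. Now \eqref{orth}, \eqref{Pieri} and
\eqref{comm} give $UK_\la=-\alpha^{-1}q^{-\la_1}K_{\la+\eb_1}$. As $\tilde D$ is
self-adjoint for $\ip\cdot_{\tilde\alpha}$,
\[
q^{-\nu_1}\ip{K_\la\tilde K_\nu}=\ip{(UK_\la)\tilde K_\nu}
=-\alpha^{-1}q^{-\la_1}\ip{K_{\la+\eb_1}\tilde K_\nu}.
\]
Therefore $g(\la,\nu):=\ip{K_\la\tilde K_\nu}/G(\la,\nu)$ is independent of
$\la_1$, and by symmetry of $\nu_1$.

Put $Y_i=q^{\la_i}$, $Z_i=q^{\nu_i}$ and $Y_0=Z_0=0$. The difference operator on
the right of \eqref{Pieri}, acting on $\la$, multiplies $G(\la,\nu)$ by
\[
(\alpha+\beta)Y_\ell+(\tilde\alpha+\beta)Z_\ell-\beta Y_\ell Z_\ell
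-\sum_{i=1}^\ell\Big(\alpha\frac{Y_i-Y_{i-1}}{Z_i}
+\tilde\alpha\frac{Z_i-Z_{i-1}}{Y_i}\Big).
\]
This is symmetric under $(Y,\alpha)\leftrightarrow(Z,\tilde\alpha)$. So the
Pieri operators in $\la$ and in $\nu$ agree on $G$. They also agree on $gG$,
since both give $\ip{p_1K_\la\tilde K_\nu}$.

Suppose that $g$ is independent of $\la_1,\dots,\la_r,\nu_1,\dots,\nu_r$ for some
$1\leq r<\ell$. Subtract $g(\la,\nu)$ times the relation for $G$ from the
relation for $gG$, and divide by $G$. Only shifts with $i>r$ survive, and
$\la_1,\dots,\la_r$ occur only in the term
\[
\alpha Y_rZ_{r+1}^{-1}\big(g(\la+\eb_{r+1},\nu)-g(\la,\nu)\big).
\]
Varying $\la_r>\la_{r+1}$ shows that $g$ is independent of $\la_{r+1}$, and by
symmetry of $\nu_{r+1}$. By induction $g=g(0,0)=1$.
\end{proof}

Let $f$ be invariant and continuous on the torus. Parseval's identity for
$\theta_\alpha f$ and $\theta_\alpha\tilde K_\nu$ now reads
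\begin{equation}\label{step}
\ip{\theta_\alpha f\tilde K_\nu}=\sum_\la\ip{fK_\la}\,G(\la,\nu)/\mathcal N_\la.
\end{equation}
We apply this $N-1$ times, with parameters $\alpha_a=-q^{1/2}u_a$, and call the
summation partitions $M^{(a)}=(M_1^{(a)},\dots,M_\ell^{(a)})$. With
$M^{(0)}=M^{(N)}=0$, the exponent in \eqref{S} is
$\frac12\sum_{a=1}^N\|M^{(a)}-M^{(a-1)}\|^2$. All sums converge absolutely, and
\begin{equation}\label{chain}
\Big\langle f\prod_{a=1}^{N-1}\theta_{\alpha_a}\Big\rangle
=S_0\bigg[\frac{\ip{fK_{M^{(1)}}}}{G(M^{(1)},0)}
\prod_{a=1}^{N-1}u_a^{2\abs{M^{(a)}}}\big(\alpha_a\beta q^{M_\ell^{(a)}}\big)_\infty\bigg].
\end{equation}
For $f=1$ the fraction equals $1$.

We next evaluate the constant terms. Let $\sigma\in\{0,1\}$, and take $\kappa$
and $\rho$ as in $R_\sigma$. For $\sigma=0$ put $e_\mu=1$. When
$\beta=\sigma q^{1/2}$ we write
\[
\theta=\theta_{-q^{1/2}},\qquad
\mathcal L(f)=(-\sigma q)_\infty^{1-N}\ip{\theta^{N-1}f}.
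\]
Let $\symp_\nu(y)$ be the irreducible character of $\mathrm{Sp}(2\ell)$ of highest
weight $\nu$.

\begin{proposition}\label{propR}
If $\mu\subseteq(\ell^n)$ and $\nu=\mu'$, then
$q^{-\abs\nu/2}\mathcal L(\symp_\nu)=e_\mu R_\sigma(\mu)$.
\end{proposition}

\begin{proof}
Let $\vartheta(x)=(x,q/x)_\infty$. For invariant $f$, Weyl's character formula gives
\begin{equation}\label{Weyl}
\ip{f\symp_\nu}=[y^\nu]\,(q)_\infty^\ell\frac f{\theta_\beta}
\prod_j\vartheta(y_j^{-2})\prod_{i<j}\vartheta(y_j/y_i)\vartheta(1/(y_iy_j)).
\end{equation}
Take $f=\theta^{N-1}$ and substitute $y_j=-q^{-1/2}x_j$. With
$\varphi(x)=\vartheta(x^2)\vartheta(x)^{N-2n-1}\vartheta(-x)^{-\sigma}$, which is
holomorphic on $\mathbb C^\times$, we get
\begin{equation}\label{Xi}
\begin{gathered}
q^{-\abs\nu/2}\ip{\theta^{N-1}\symp_\nu}=(-1)^{\abs\nu}[x^\nu]\,\Xi(x),\\
\Xi(x)=(q)_\infty^\ell\prod_j\varphi(x_j)\vartheta(x_j)^{2n}
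\prod_{i<j}\vartheta(x_j/x_i)\vartheta(x_ix_j).
\end{gathered}
\end{equation}

For $m\geq1$ put $r_i=\rho_n+m-i$ and $\kappa_m=2r_1+2$, and let
\[
f_r(x)=\sum_{j\in\Z}\varepsilon^jq^{\kappa_mj^2/2+rj}
\big(x^{-r-\kappa_mj}-\varepsilon x^{r+\kappa_mj}\big).
\]
The Macdonald identities for $\mathrm C_m^{(1)}$, $\mathrm A_{2m}^{(2)}$ and
$\mathrm A_{2m-1}^{(2)}$ \cite{Mac72}, in the determinantal form of \cite{RS},
state that
\begin{equation}\label{Mac}
\det_{1\leq i,j\leq m}\big(x_j^{r_1}f_{r_i}(x_j)\big)
=C_0\,(q)_\infty^m\prod_j\varphi(x_j)\prod_{i<j}x_j\vartheta(x_i/x_j)\vartheta(x_ix_j).
\end{equation}
Here $C_0=2(-q)_\infty$ if $\sigma=1$ and $N$ is even, and $C_0=1$ otherwise.
Call the right side $\mathcal M_m$.

Take $m=\ell+n$, so that $\kappa_m=\kappa$, and use the variables
$(x_\ell,\dots,x_1,\zeta_1,\dots,\zeta_n)$. As $\zeta\to(1^n)$,
\[
\mathcal M_m/\mathcal M_n(\zeta)\longrightarrow\Xi(x)\prod_jx_j^{\ell-j}.
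\]
Since $0\leq r_i<\kappa/2$, the coefficient of $x^{s-1}$ in $x^{r_1}f_{r_i}(x)$
is $\delta_{si}$ for $1\leq s\leq m$, except that it is doubled when $r_i=0$. The
numbers $\nu_j+\ell-j$ and $\ell-1+i-\mu_i$ together make up $\{0,\dots,m-1\}$
\cite[I.(1.7)]{Mac95}. Laplace expansion of \eqref{Mac} therefore gives
\[
(-1)^{\abs\nu}[x^\nu]\,\Xi(x)=e_\mu\lim_{\zeta\to(1^n)}
\frac{\det_{1\leq i,j\leq n}\big(\zeta_j^{r_1}f_{\mu_i+\rho_i}(\zeta_j)\big)}
{\mathcal M_n(\zeta)}.
\]
Divide numerator and denominator by
$\det(\zeta_j^{-\rho_i}-\varepsilon\zeta_j^{\rho_i})$, which up to a monomial is
$\mathcal M_n$ at $q=0$. The denominator then tends to
$(q)_\infty^{N(N-1)/2}(-\sigma q)_\infty^{1-N}$. The numerator tends to the sum in
\eqref{R}, because
$\det(\zeta_j^{-v_i}-\varepsilon\zeta_j^{v_i})/
\det(\zeta_j^{-\rho_i}-\varepsilon\zeta_j^{\rho_i})\to d(v)/d(\rho)$.
\end{proof}

\section{Proof of Theorems~\ref{thmp1} and \ref{thmBW}}

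\begin{proof}[Proof of Theorem~\ref{thmp1}]
Take $f=1$ and $\beta=0$ in \eqref{chain} and let $u\to q^{1/2}$. The left side of
\eqref{WZ} becomes $\ip F$, where $F=\theta_{-q}^{\,n}\theta_{-1}^{\,N-1-n}$. We
compute this by \eqref{Weyl} with $\nu=0$. Put
\[
F_0=\prod_jy_j^n\,\vartheta(-1/y_j)^{N-1}.
\]
For odd $N$ we have $F=F_0$, and for even $N$ we have $F\prod_j(1+y_j)=F_0$.

In the even case $F$ may still be replaced by $F_0$ on the right of \eqref{Weyl}.
Indeed, the function there, multiplied by $y_1^\ell y_2^{\ell-1}\cdots y_\ell$, is
alternating under signed permutations. For nonempty $J\subseteq[\ell]$ the vector
$(\ell,\dots,1)-\sum_{j\in J}\eb_j$ has a zero entry or two equal entries, so its
coefficient vanishes.

Substituting $y_j=-1/x_{\ell+1-j}$ now gives
$\ip F=(-1)^{n\ell}[x^{(n^\ell)}]\,\Xi(x)$. By \eqref{Xi} and
Proposition~\ref{propR} this equals $R_0((\ell^n))$.
\end{proof}

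\begin{proof}[Proof of Theorem~\ref{thmBW}]
By analytic continuation we may assume $q^{1/2}<u<q^{-1/2}$ and
$0<\beta,\gamma<1$. The bounded Littlewood identity of Rains and Warnaar
\cite[(4.1.15)]{RW}, written as an integral by Mimachi's Cauchy identity
\cite{Mimachi}, states that for a finite alphabet $x$
\[
\sum_{\la_1\leq2\ell}h_\la(\beta,\gamma)P_\la(x;q)
=(\beta\gamma)_\infty\Big\langle\theta_\gamma^{-1}\prod_{i,j}(1+x_iy_j^\pm)\Big\rangle.
\]
Let $x$ increase to $\{u_aq^{s+1/2}\}$. By monotone convergence, the left side of
the theorem is \eqref{chain} with $f=(\beta\gamma)_\infty/\theta_\gamma$. It
remains to compute $\ip{fK_\la}$.

Put $\Psi(\gamma)=(\tilde\alpha\gamma,\beta\gamma)_\infty/\theta_\gamma$. The
rational function of $\xi$
\[
\frac{\gamma(1-\tilde\alpha\xi)(1-\beta\xi)}{\xi(q\xi-\gamma)\prod_j(1-\xi y_j^\pm)}
\]
has residues $-1$ at $0$, $\Psi(\gamma/q)/\Psi(\gamma)$ at $\gamma/q$, and
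$-\tilde A_w(\Gamma_w\Psi/\Psi-1)$ at each $w$. They sum to zero, so
$\tilde D\Psi(\gamma)=\Psi(\gamma/q)$. The coefficient of $\gamma^r$ in $\Psi$
thus has eigenvalue $q^{-r}$ and degree at most $r$. Comparing coefficients of
$y_1^r$ shows that it is $\tilde K_{(r)}/(q)_r$. By Proposition~\ref{propG} and
Euler's sum,
\[
\frac{\ip{fK_\la}}{G(\la,0)}
=\frac1{(\tilde\alpha\gamma)_\infty}\sum_{r\geq0}
\frac{q^{r^2/2-r\la_1}(\gamma/u)^r}{(q)_r}
=\big({-\gamma}q^{1/2-\la_1}/u\big)_{\la_1}.\qedhere
\]
\end{proof}

\section{Proof of Theorems~\ref{thmAG} and \ref{thmB}}

We treat both theorems at once, with $\sigma\in\{0,1\}$, $\alpha=-q^{1/2}$,
$\beta=\sigma q^{1/2}$ and $M_k^{(a)}=-\sigma M_\ell^{(a)}$. Let $t=1/q$ and
$z=(z_1,\dots,z_\ell)$. The main object is
\[
\mathcal G(z)=\sum_{T_1,\dots,T_\ell\subseteq[N]}S_\sigma\big[q^{L_T}\big]
\prod_cz_c^{\abs{T_c}}.
\]
We expand it in Hall--Littlewood polynomials, extract the tableaux from it, and
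then identify its coefficients with constant terms.

\subsection*{Difference operators}
In this subsection $M=(M^{(1)},\dots,M^{(N-1)})\in\Nat^{N-1}$ is a single row. We
set $M^{(N)}=0$ and $M^{(0)}=g$, a parameter. Let $X_b=q^{M^{(b-1)}-M^{(b)}}$ and
$X^I=\prod_{b\in I}X_b$, and let $\tau_a$ be the shift $M\mapsto M+\eb_a$. For a
single variable $z$ define
\begin{align*}
H(z)&=\sum_{J\subseteq[N]}z^{\abs J}X^J\prod_{a\in J^+}(1-\tau_a),\\
E(z;M,M')&=\sum_{I\subseteq[N]}z^{\abs I}
q^{g\,\mathbf 1(1\in I)+\sum_{a\in I^+}M^{(a)}-\sum_{a\in I^-}M'^{(a)}}.
\end{align*}
Let $Q(M)=q^{\frac12MCM^\top-gM^{(1)}}$ and $(x)_M=\prod_a(x)_{M^{(a)}}$, with
$1/(q)_m=0$ for $m<0$. For $\Phi$ of at most exponential growth put
\[
(\mathcal B\Phi)(M')=\sum_M\frac{Q(M)\Phi(M)}{(q)_{M-M'}},\qquad
\mathcal B_\sigma\Phi=\sum_M\frac{Q(M)\Phi(M)}{(q)_M(-\sigma q)_M}.
\]

\begin{lemma}\label{lemH}
\textup{(a)} $H(z)$ sends the function $M'\mapsto1/(q)_{M-M'}$ to
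$M'\mapsto E(z;M,M')/(q)_{M-M'}$.

\textup{(b)} Inserting $E(z;M,M')$ in the sum $\mathcal B\Phi$, or
$E(z;M,-\sigma M)$ in the sum $\mathcal B_\sigma\Phi$, has the same effect as
replacing $\Phi$ by $H(z)\Phi$.

\textup{(c)} The operators $H(z)$ commute with one another and with $\mathcal B$.

\textup{(d)} With $M_1^{(0)}=M_1^{(N)}=0$,
\[
\mathcal G(z)=\sum_{\la\subseteq(N^\ell)}P_\la(z;t)\,
S_\sigma\Big[q^{-\sum_{c=1}^\ell M_1^{(\la_c)}}\Big].
\]
\end{lemma}

\begin{proof}
Part (a) follows from $1/(q)_m-1/(q)_{m-1}=q^m/(q)_m$.

For (b), the term of $E$ indexed by $I$ is $z^{\abs I}X^I\prod_{a\in I^-}(1-d_a)$,
where $d_a=1-q^{M^{(a)}-M'^{(a)}}$, and $M'=-\sigma M$ in the second case. In
both cases $d_a$ cancels the last factor of the $a$th denominator. Expand the
product as a sum over $S\subseteq I^-$, and shift $M$ by $\sum_{a\in S}\eb_a$.
This restores the denominator. No two elements of $S$ are adjacent, so the shift
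turns $X^IQ$ into $X^JQ$, where $J$ is obtained from $I$ by replacing each
$a\in S$ by $a+1$. The map $(I,S)\mapsto(J,S)$ is a bijection onto the pairs with
$S\subseteq J^+$, which proves (b). Together, (a) and (b) give
$H(z)\mathcal B=\mathcal BH(z)$.

Now regard the $X_b$ as independent variables. For a partition $\la$ with
$\la_1\leq N$ we have $\tau_aX^{\la'}=t^{m_a(\la)}X^{\la'}$. By the formula for
skew Hall--Littlewood polynomials in one variable
\cite[III.($5.8'$), ($5.14'$)]{Mac95},
\begin{equation}\label{branch}
H(z)X^{\la'}=\sum_{\nu_1\leq N}P_{\nu/\la}(z;t)X^{\nu'}.
\end{equation}
Skew Hall--Littlewood polynomials are symmetric, so the commutator of $H(z_1)$ and
$H(z_2)$ annihilates every $X^{\la'}$. It is a polynomial in the $\tau_a$, and
the $m_a(\la)\in\Nat$ are arbitrary, so it is zero. This proves (c).

Finally take $g=0$. By (b) and (c),
\[
\mathcal G=\mathcal B_\sigma H(z_1)\,\mathcal BH(z_2)\cdots\mathcal BH(z_\ell)1
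=\mathcal B_\sigma\mathcal B^{\ell-1}H(z_1)\cdots H(z_\ell)1.
\]
Part (d) follows from \eqref{branch}, since $X^{\la'}=q^{-\sum_cM^{(\la_c)}}$.
\end{proof}

\subsection*{The reflection principle}
Put
\[
\Delta(z)=\prod_c(1-z_c)^{1-\sigma}\prod_{c<d}(1-z_d/z_c)(1-z_cz_d).
\]

\begin{lemma}\label{lemT}
The left side of Theorem~\ref{thmAG} \textup{(}$\sigma=0$\textup{)} or
Theorem~\ref{thmB} \textup{(}$\sigma=1$\textup{)} equals
$[z^\nu]\,\Delta\mathcal G$, where $\nu=\mu'$.
\end{lemma}

\begin{proof}
We first note that $E(z;M,-\sigma M)$ with $g=0$ is palindromic of degree $N$.
For $\sigma=1$, complementing $I$ interchanges $I^+$ and $I^-$ and preserves the
power of $q$. For $\sigma=0$,
\[
E(z;M,0)=\sum_S(1+z)^{N-2\abs S}\prod_{a\in S}z\big(q^{M^{(a)}}-1\big),
\]
summed over $S\subseteq[N-1]$ with no two elements adjacent. With
Lemma~\ref{lemH}(d), this shows that $(z_1\cdots z_\ell)^{-N/2}\mathcal G$ is
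invariant under signed permutations.

Encode an arbitrary sequence $T$ by the path $\hb(0),\dots,\hb(N)$, where
$h_c(b)=b/2-\abs{T_c\cap[b]}$. Let $\mathcal C$ be the chamber
$h_1\leq\cdots\leq h_\ell$, with the further condition $h_1\geq0$ if $\sigma=0$,
and $h_1+h_2\geq0$ if $\sigma=1$ and $\ell\geq2$. Its reflection group $W$ has type
$\mathrm B_\ell$ or $\mathrm D_\ell$ and Weyl vector $\varrho_c=c-(1+\sigma)/2$.
The tableaux of the theorems are exactly the sequences whose path stays in
$\mathcal C$ and ends at $\bar\nu=(N/2-\nu_c)_c$. By the invariance just noted and
Weyl's denominator formula,
\begin{equation}\label{alt}
[z^\nu]\,\Delta\mathcal G=\sum_{w\in W}\sgn(w)
\sum_{T:\ \hb(N)+\varrho=w(\bar\nu+\varrho)}S_\sigma\big[q^{L_T}\big].
\end{equation}
Paths that stay in $\mathcal C$ occur only with $w=1$. We show that the others cancel.

Suppose a path first leaves $\mathcal C$ at time $b$. Then $\hb(b)+\varrho$ lies on
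a wall of $\mathcal C$, and so $b<N$. Fix the sets $T_c\cap[b]$ and choose such a
wall, with reflection $s$. It suffices to show that the continuations with
displacement $\hb(N)-\hb(b)$ equal to $v$ and to $s(v)$ have the same total
weight, for then the terms $w$ and $sw$ cancel in \eqref{alt}.

\emph{The wall $h_c=h_{c+1}$.} Here $b\notin T_c$ and $b\in T_{c+1}$. Put $i=k-c$.
Fix all the other columns, and all the $M_j^{(a)}$ except those with $j=i$ and
$a>b$. Let $g=M_i^{(b)}$. The terms of the exponent that link position $b$ with
the free variables are
\[
-gM_i^{(b+1)}+g\,\mathbf 1(b+1\in T_c)+g\,\mathbf 1(b+1\in T_{c+1})-g.
\]
Apply Lemma~\ref{lemH}(a),(b) to the $N-b$ letters $b+1,\dots,N$ with this value
of $g$. Up to a constant factor, the generating function of the continuations of
$T_c$ and $T_{c+1}$ is
\[
\big(\mathcal BH(z_c)H(z_{c+1})\Phi\big)(M_{i+1}),\qquad
\Phi(M)=1/(q)_{M_{i-1}-M},
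\]
where rows are restricted to $a>b$, and $\mathcal B_\sigma$ replaces $\mathcal B$
if $c=1$. By Lemma~\ref{lemH}(c) this is symmetric in $z_c$ and $z_{c+1}$.

\emph{The wall $h_1=0$, for $\sigma=0$.} Here $b\in T_1$. Position $b$ of the
first column contributes nothing to $L_T$, since $M_k^{(b)}=0$. The generating
function of the continuations of $T_1$ is then a multiple of $E(z_1;M_\ell,0)$ on
$N-b$ letters with $g=0$, which is palindromic.

\emph{The wall $h_1+h_2=0$, for $\sigma=1$.} Complementing $T_1$ in $[N]$ negates
$h_1$ and preserves $L_T$. This reduces the claim to that for the wall $h_1=h_2$.
\end{proof}

\subsection*{Raising operators}
Since $\Gamma_w\theta=(q^{1/2}w)^{-1}\theta$, we have for $r\in\Z$
\[
D_r:=\theta^{-r}D\theta^r=\mathcal A\big[(q^{1/2}w)^{-r}\big]+B.
\]
Operators of this kind are studied by Di Francesco and Kedem \cite{DK}. The
product formula below is modelled on the vertex operators of Shimozono and
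Zabrocki \cite{SZ}. Put $V_\la=D_{\la_1}\cdots D_{\la_\ell}1$ and
\begin{align*}
\omega(z)&=\frac1{(1-z)^{1-\sigma}\prod_j(1-q^{-1/2}zy_j^\pm)},\\
\Omega_r&=\prod_{c=1}^r\omega(z_c)\prod_{1\leq c<d\leq r}\frac{1-tz_cz_d}{1-z_cz_d}.
\end{align*}

\begin{lemma}\label{lemV}
We have $\Omega_\ell=\sum_\la P_\la(z;t)V_\la$. Moreover,
\[
\mathcal L(V_\la)=
\begin{cases}
S_\sigma\big[q^{-\sum_cM_1^{(\la_c)}}\big]&\text{if $\la_1\leq N$},\\
0&\text{if $N<\la_1<N+2\ell$}.
\end{cases}
\]
\end{lemma}

\begin{proof}
The function $\omega(z)/z$ has residues $1$ at $0$ and $-A_w$ at $q^{1/2}w$. Its
only other possible pole is $z=1$, where the residue is therefore $-B$. Suppose
that $f^\sharp(z)$ is a Laurent polynomial in $z$ of degree less than $m+2\ell$,
with $f^\sharp(q^{1/2}w)=\Gamma_wf$ for all $w$ and $f^\sharp(1)=f$. Summing the
residues of $z^{-m-1}\omega f^\sharp$ gives
\begin{equation}\label{res}
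D_mf=[z^m]\,\omega(z)f^\sharp(z).
\end{equation}
In particular $D_m1=0$ for $-2\ell<m<0$.

Let $f$ be the coefficient of $P_\la(z_1,\dots,z_r;t)$ in $\Omega_r$. Let
$f^\sharp(z)$ be the same coefficient in
\[
\Omega_r\prod_{c=1}^r\frac{(1-tz_cz)(1-z_c/z)}{(1-z_cz)(1-tz_c/z)}.
\]
Then $f^\sharp(q^{1/2}w)=\Gamma_wf$ and $f^\sharp(1)=f$. By the Pieri rule
\cite[III.(5.7)]{Mac95}, a factor $z^s$ from $\prod_c(1-tz_cz)/(1-z_cz)$ adds a
horizontal strip of size $s$. Hence $f^\sharp$ has degree at most $\la_1$, and
\eqref{res} applies for $m\geq\la_1$.

By \cite[III.(2.15), (4.4)]{Mac95}, the coefficient of $P_\la$ in a symmetric
series $\Phi$ is $[z^\la]\,\Phi\prod_{c<d}(1-z_d/z_c)/(1-tz_d/z_c)$. So
\eqref{res} says that $D_mf$ is the coefficient of $P_{(m,\la)}$ in
$\Omega_{r+1}(z,z_1,\dots,z_r)$. The first claim follows by induction on $r$. All
the intermediate functions are invariant Laurent polynomials.

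For such a polynomial $f$ and $a\geq1$, \eqref{adj} and \eqref{orth} give
\[
\ip{\theta^{a-1}(D_af)K_\pi}=\ip{D(\theta^af)K_\pi}_\alpha
=q^{-\pi_1}\ip{\theta^{a-1}fK_\pi}.
\]
Repeat the derivation of \eqref{chain} with $u=1$. Before the $a$th use of
\eqref{step}, apply $D_a$ once for each part of $\la$ equal to $a$. Each
application inserts a factor $q^{-M_1^{(a)}}$. Parts equal to $0$ have no effect
because $D_01=1$, and parts equal to $N$ have none by the last display with
$\pi=0$. Since $\alpha\beta=-\sigma q$, this gives the case $\la_1\leq N$.

Finally, $D_r$ has adjoint $D_{-r}$ by \eqref{adj}. For $N<r<N+2\ell$ we get
\[
\ip{\theta^{N-1}D_rf}=\ip{fD_{-r}\theta^N}_\alpha
=\ip{f\theta^ND_{N-r}1}_\alpha=0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thmAG} and \ref{thmB}]
The polynomial $P_\la(z;t)\prod_{c<d}(z_c-z_d)$ is a multiple of the
antisymmetrisation of $z^\la\prod_{c<d}(z_c-tz_d)$. Each of its monomials
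therefore has an exponent that is at least $\la_1$. It follows that
$[z^\nu]\,\Delta P_\la=0$ when $\la_1\geq\nu_1+\ell$. Since
$\nu_1+\ell\leq N+2\ell$, Lemmas~\ref{lemH}(d) and \ref{lemV} give
\[
[z^\nu]\,\Delta\mathcal G=\mathcal L\big([z^\nu]\,\Delta\Omega_\ell\big).
\]
The quantity $[z^\nu]\,\Delta\Omega_\ell$ is the coefficient of the Schur function
$s_\nu(z)$ in
\[
\frac{\prod_{c<d}(1-tz_cz_d)}{\prod_{c,j}(1-q^{-1/2}z_cy_j^\pm)}
=\sum_\pi q^{-\abs\pi/2}\symp_\pi(y)s_\pi(z),
\]
where the equality is the symplectic Cauchy identity \cite{Weyl}. Hence
$[z^\nu]\,\Delta\mathcal G=q^{-\abs\nu/2}\mathcal L(\symp_\nu)$.
Lemma~\ref{lemT} and Proposition~\ref{propR} complete the proof.
\end{proof}

\end{document}
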